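\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}

\title{\textbf{Long cycles in Eulerian digraphs}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A digraph is Eulerian if each vertex has equal indegree and outdegree.
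We prove that every Eulerian digraph with $n$ vertices and $m\ge1$ arcs
has a directed cycle of length at least
\[
 \frac{m}{9n}.
\]
This settles a conjecture of Bollob\'as and Scott from 1996 and is best
possible up to the constant. The bound extends to arbitrary real weights
on the arcs. Equivalently, every Eulerian digraph has a fractional
decomposition into at most $9n$ cycles, which is the fractional form of a
conjecture of Bienia and Meyniel, Dean, and Bollob\'as and Scott. The
proof adapts the count of rooted copies in initial segments of vertex
orderings, recently used for trees and forests. We allow vertices to
repeat in the ordering, and we offset most of the loss caused by a path
running into itself against a gain for lighter paths.
\end{abstract}

\section{Introduction}\label{sec:intro}

A digraph is \emph{Eulerian} if the indegree of each vertex equals its
outdegree; we do not require it to be connected. In a general digraph, a
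large number of arcs says nothing about directed cycles, as a transitive
tournament shows. The arcs of an Eulerian digraph, on the other hand, can
be partitioned into directed cycles, and one may ask how long a cycle is
forced by the number of arcs.

For undirected graphs the answer is the theorem of Erd\H{o}s and
Gallai~\cite{EG59}: a graph with $n$ vertices and $m\ge n$ edges has a
cycle of length at least $2m/(n-1)$. Bondy and Fan~\cite{BF91} extended
this to $2$-edge-connected graphs with nonnegative edge weights. In 1996,
Bollob\'as and Scott~\cite{BS96} conjectured that there is an absolute
constant $c>0$ such that every Eulerian digraph with $n$ vertices, $m$
arcs and average outdegree $d=m/n>0$ has a directed cycle of length at
least $cd$. The usual reduction to large minimum degree is not available,
since deleting a vertex destroys the balance of degrees.

Huang, Ma, Shapira, Sudakov and Yuster~\cite{HMSSY13} found a cycle of
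length $\Omega(\max\{\sqrt d,\ d^2/n\})$, which proves the conjecture for
dense digraphs. Knierim, Larcher, Martinsson and Noever~\cite{KLMN21}
decomposed every Eulerian digraph of maximum degree $\Delta$ into
$O(n\log\Delta)$ cycles, one of which must have length
$\Omega(d/\log\Delta)$. To our knowledge, $\Omega(\sqrt d)$ has remained
the best bound in terms of $d$ alone. More is known for paths. Answering
a question from~\cite{HMSSY13}, Janzer, Sudakov and Tomon~\cite{JST21}
showed that every vertex of a connected Eulerian digraph starts a path of
length $\Omega(d^{1/2+1/40})$. Without a prescribed first vertex,
Knierim, Larcher and Martinsson~\cite{KLM21} obtained a path of length
$\Omega(d/\log d)$.

In 2026 the Erd\H{o}s--S\'os conjecture was proved by GPT-6 Astra, by
counting rooted copies of a tree in initial segments of vertex orderings;
see~\cite{Fre26,RS26}. Liu and Gao~\cite{LG26} developed this count for
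antidirected forests. Mubayi and Verstra\"ete~\cite{MV26} gave a version
for oriented trees in Eulerian digraphs, which yields a directed path of
length at least $d$. These results concern acyclic subdigraphs. We extend
the method to cycles and prove the conjecture of Bollob\'as and Scott,
together with a weighted form.

\begin{theorem}\label{thm:main}
Let $D$ be an Eulerian digraph with $n$ vertices and $m\ge1$ arcs. Then
$D$ has a directed cycle of length at least $m/(9n)$. More generally, for
every weighting $\omega:A(D)\to\R$ with $\omega(D)>0$, some directed
cycle $C$ of $D$ satisfies
\[
 \omega(C)\ge\frac{\omega(D)}{9n}.
\]
\end{theorem}

Here $\omega(H)$ denotes the total weight of the arcs of $H$. A disjoint
union of complete digraphs of order $d+1$ has average outdegree $d$ and
no cycle longer than $d+1$. So the theorem is sharp apart from the
constant $9$, which cannot be replaced by a number smaller than $1$.

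Bienia and Meyniel~\cite{BM86}, Dean~\cite{Dean86}, and Bollob\'as and
Scott~\cite{BS96} conjectured that every Eulerian digraph decomposes into
$O(n)$ cycles. A \emph{fractional cycle decomposition} of $D$ assigns a
number $z_C\ge0$ to each directed cycle $C$ so that
$\sum_{C\ni e}z_C=1$ for every arc $e$; its \emph{size} is $\sum_Cz_C$.
Part~(i) below is the fractional form of this conjecture. Part~(ii)
replaces the maximum degree by the average degree in the bound
of~\cite{KLMN21}, and part~(iii) gives the correct order of magnitude in
the problem studied in~\cite{JST21}.

\begin{corollary}\label{cor:main}
Let $D$ be an Eulerian digraph with $n$ vertices and $dn$ arcs.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $D$ has a fractional cycle decomposition of size at most $9n$.
\item If $d\ge1$, then $D$ decomposes into at most $9n\ln d+n$ directed
cycles.
\item If $D$ is connected, then every vertex starts a directed path of
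length at least $d/9-1$.
\end{enumerate}
\end{corollary}

We take two devices from the rooted count, in the form presented
in~\cite[Section~2.2]{LG26}. The root of a copy is moved along an arc,
and the loss is charged to the first index at which a monotone property
holds. An ordering is cut after its shortest initial segment with a given
property, so that the rest can be treated independently. Applied to paths
directly, this count loses the same amount at every length, so it bounds
$m$ in terms of the longest path, which may be far longer than every
cycle.

We overcome this in three steps. First, we replace orderings by words, in
which vertices may repeat. The losses then become proportional to the
quantities being counted. Second, if a path ending at $u$ cannot be
extended along an arc $uv$ because it already contains $v$, then erasing
one cycle leaves a slightly lighter path to $v$ in a shorter initial
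segment. With exponential weights, this gain offsets all but a bounded
part of the loss. Third, taking logarithms gives a potential on the
vertices whose differences dominate the arc weights, up to a bounded
error at each vertex. In an Eulerian digraph these differences sum to
zero.

The counting lemmas are in Section~\ref{sec:prelim}. The potential is
constructed in Section~\ref{sec:root}, for arbitrary digraphs, and
Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are deduced in
Section~\ref{sec:main-proof}.

\section{Notation and preliminaries}\label{sec:prelim}

Our digraphs are finite and loopless, with at most one arc from $u$ to
$v$ for each ordered pair $(u,v)$. Paths and cycles are directed and have
no repeated vertices. A single vertex is a path of length zero, and two
opposite arcs form a cycle of length two.

\subsection{Notation}

Fix a digraph $D$ with vertex set $V$ and arc set $A(D)$, and put
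$n=|V|\ge1$. The sets of outneighbours and inneighbours of $v$ are
$N^+(v)$ and $N^-(v)$. For a real number $a$, let $a_+=\max\{a,0\}$.

A \emph{word} is a finite sequence of vertices, called its
\emph{letters}; repetitions are allowed. We write $|W|$ for the length of
$W$, $\varnothing$ for the empty word, and $UW$ for the concatenation of
$U$ and $W$. The word $U$ is an \emph{initial segment} of $UW$, and it is
\emph{proper} if $W\ne\varnothing$. We write $U\preceq W$ if $U$ can be
obtained from $W$ by deleting letters. For $v\in V$, the word $W-v$ is
obtained from $W$ by deleting all occurrences of $v$.

A family $\cA$ of words is \emph{increasing} if $U\in\cA$ and
$U\preceq W$ imply $W\in\cA$. For any family $\cE$ and any word $U$, put
\[
 \cE/U=\{W:UW\in\cE\}.
\]
If $\cE$ is increasing, then so is $\cE/U$.

Give each word the mass
\[
 \mu(W)=2x^{|W|+1},\qquad\text{where }x=\frac1{n+2}.
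\]
The total mass is $2x/(1-nx)=1$, and
\begin{equation}\label{eq:concatenation}
 \mu(UW)=x^{|U|}\mu(W)=x^{|W|}\mu(U).
\end{equation}
For a bounded function $g$ on words, let
$\E g(W)=\sum_W\mu(W)g(W)$.

\subsection{Counting words}\label{ss:counting}

Let $\cA$ be an increasing family. A position in a word $W\in\cA$ is
\emph{critical} if deleting the letter in that position gives a word
outside $\cA$. In particular, the last position is critical exactly when
no proper initial segment of $W$ lies in $\cA$. The first lemma says that
every position is critical as often as the last one. It takes the place
of the transposition and the omitted first index in the leaf step
of~\cite{LG26}.

\begin{lemma}\label{lem:critical}
Let $\cA$ be increasing. For $1\le i\le t$, the number of words of length
$t$ in $\cA$ in which position $i$ is critical is a number $c_t$
independent of $i$. Moreover,
\[
 \sum_{t\ge1}c_tn^{-t}\le1.
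\]
\end{lemma}

\begin{proof}
Let $N_t$ be the number of words of length $t$ in $\cA$. Exactly
$nN_{t-1}$ words of length $t$ become members of $\cA$ when position $i$
is deleted, and all of them belong to $\cA$. Hence $c_t=N_t-nN_{t-1}$.
The partial sums telescope:
$\sum_{t=1}^Tc_tn^{-t}=N_Tn^{-T}-N_0\le1$.
\end{proof}

\begin{lemma}[Appending a letter]\label{lem:append}
Every bounded function $g$ on words satisfies
\[
 \sum_{u\in V}\bigl(\E g(Wu)-\E g(W)\bigr)
 =2\bigl(\E g(W)-g(\varnothing)\bigr).
\]
\end{lemma}

\begin{proof}
Classifying the nonempty words by their last letter and
using~\eqref{eq:concatenation}, we get
\[
 \E g(W)=2xg(\varnothing)+x\sum_{u\in V}\E g(Wu).
\]
Multiply by $n+2$ and rearrange.
\end{proof}

\begin{lemma}[Deleting a vertex]\label{lem:delete}
Every increasing family $\cA$ satisfies
\[
 \sum_{v\in V}\mu\{W\in\cA:W-v\notin\cA\}\le\frac12.
\]
\end{lemma}

\begin{proof}
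Consider a pair $(W,v)$ with $W\in\cA$ and $W-v\notin\cA$. Delete the
occurrences of $v$ one at a time from right to left, and let $W'$ be the
last word in this process that belongs to $\cA$. The last occurrence of
$v$ in $W'$ is in a critical position. Put $t=|W'|$, and let this
position be the $j$th from the end, so that $1\le j\le t$.

The pair $(W',j)$ determines $v$. The word $W$ is obtained from $W'$ by
inserting some number of copies of $v$ after each of the last $j$
letters. Thus the words $W$ that lead to a given pair $(W',j)$ have total
mass at most
\[
 \mu(W')(1+x+x^2+\cdots)^j=2x^{t+1}(1-x)^{-j}.
\]
By Lemma~\ref{lem:critical}, there are at most $c_t$ choices of $W'$ for
each $t$ and $j$. The sum in the statement is therefore at most
\[
 \begin{split}
 \sum_{t\ge1}2c_tx^{t+1}\sum_{j=1}^t(1-x)^{-j}
 &=\sum_{t\ge1}2c_tx^t\bigl((1-x)^{-t}-1\bigr)\\
 &=\sum_{t\ge1}2c_tn^{-t}
 \left[\left(\frac n{n+1}\right)^t-\left(\frac n{n+2}\right)^t\right].
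 \end{split}
\]
Put $s=(n/(n+1))^t$. Since $n/(n+2)\ge(n/(n+1))^2$, the expression in
square brackets is at most $s-s^2\le1/4$. The inequality in
Lemma~\ref{lem:critical} finishes the proof.
\end{proof}

\subsection{Shortest initial segments}\label{ss:segments}

For an increasing family $\cC$, let $\cC^\circ$ consist of the words in
$\cC$ that have no proper initial segment in $\cC$. The members of $\cC$
are exactly the words $UW$ with $U\in\cC^\circ$, and this representation
is unique. By~\eqref{eq:concatenation}, every family $\cE$ satisfies
\begin{equation}\label{eq:cut}
 \mu(\cE\cap\cC)=\sum_{U\in\cC^\circ}x^{|U|}\mu(\cE/U).
\end{equation}
In particular, $\mu(\cC)=\sum_{U\in\cC^\circ}x^{|U|}$. The next lemma is
a case of Doob's maximal inequality.

\begin{lemma}\label{lem:maximal}
Let $\cB$ be increasing, and put $\cH=\{U:\mu(\cB/U)\ge1/3\}$. Then $\cH$
is increasing and $\mu(\cH)\le3\mu(\cB)$.
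\end{lemma}

\begin{proof}
If $U\preceq U'$, then $\cB/U\subseteq\cB/U'$, so $\cH$ is increasing.
By~\eqref{eq:cut},
\[
 \mu(\cB)\ge\sum_{U\in\cH^\circ}x^{|U|}\mu(\cB/U)\ge\frac13\mu(\cH).
 \qedhere
\]
\end{proof}

The bound in Lemma~\ref{lem:delete} does not decrease with $\mu(\cA)$.
The following inequality is the substitute that we need for families of
small mass. In it, the vertex $v$ is deleted only after the word has
entered a family $\cC_v$.

\begin{theorem}[Relative deletion inequality]\label{thm:relative}
Let $\cA\subseteq\cB$ be increasing families, and let $S\subseteq V$. For
each $v\in S$, let $\cC_v$ be an increasing family, and put
\[
 \cL_v=\{UW:U\in\cC_v^\circ,\ UW\in\cA,\ U(W-v)\notin\cA\}.
\]
Then
\[
 \sum_{v\in S}\left(\mu(\cL_v)-\frac12\mu(\cC_v\setminus\cB)\right)_+
 \le\frac32\mu(\cB).
\]
\end{theorem}

\begin{proof}
Let $\cH$ be as in Lemma~\ref{lem:maximal}. Let $\cL_v'$ consist of the
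words $UW\in\cL_v$, with $U\in\cC_v^\circ$, for which $U\notin\cH$, and
put $\cL_v''=\cL_v\setminus\cL_v'$.

Suppose that $U\in\cC_v^\circ\setminus\cH$. Then $\mu(\cB/U)<1/3$. As
$\cL_v\subseteq\cB$, and as every word beginning with $U$ lies in
$\cC_v$, we have
\[
 \mu(\cL_v/U)\le\mu(\cB/U)\le\frac12\bigl(1-\mu(\cB/U)\bigr)
 =\frac12\mu\bigl((\cC_v\setminus\cB)/U\bigr).
\]
Multiply by $x^{|U|}$ and sum over these $U$. By~\eqref{eq:cut},
\begin{equation}\label{eq:first-part}
 \mu(\cL_v')\le\frac12\mu(\cC_v\setminus\cB).
\end{equation}

Now let $UW\in\cL_v''$, where $U\in\cC_v^\circ\cap\cH$. Write the same
word as $U_0W_0$ with $U_0\in\cH^\circ$. Then $U_0$ is an initial segment
of $U$, so $U_0(W_0-v)\preceq U(W-v)$. It follows that $W_0\in\cA/U_0$
and $W_0-v\notin\cA/U_0$. The family $\cH$ does not depend on $v$. We may
therefore apply Lemma~\ref{lem:delete} to each family $\cA/U_0$, which
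gives
\begin{equation}\label{eq:second-part}
 \begin{split}
 \sum_{v\in S}\mu(\cL_v'')
 &\le\sum_{U_0\in\cH^\circ}x^{|U_0|}
 \sum_{v\in V}\mu\{W_0\in\cA/U_0:W_0-v\notin\cA/U_0\}\\
 &\le\frac12\mu(\cH)\le\frac32\mu(\cB).
 \end{split}
\end{equation}
By~\eqref{eq:first-part}, the term for $v$ in the statement is at most
$\mu(\cL_v'')$, so~\eqref{eq:second-part} proves the theorem.
\end{proof}

\section{Moving the root along an arc}\label{sec:root}

In this section $D$ need not be Eulerian. Fix a weighting
$\omega:A(D)\to\R$ such that
\begin{equation}\label{eq:light-cycles}
 \omega(C)\le1\qquad\text{for every cycle }C\text{ of }D.
\end{equation}

\subsection{Rooted paths}

The \emph{root} of a path $P=v_0v_1\ldots v_\ell$ is its last vertex
$v_\ell$. A word $W$ \emph{supports} $P$ if
$v_0v_1\ldots v_{\ell-1}\preceq W$. Thus the root need not occur in $W$,
and every word supports every path of length zero. For $v\in V$, define
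\[
 F_v(W)=\max\{\omega(P):P\text{ is a path with root }v
 \text{ supported by }W\}.
\]
For an arc $uv$, define
\[
 F_{uv}(W)=F_v(Wu)-\omega(uv).
\]
Each of these functions takes finitely many values and is nondecreasing
with respect to $\preceq$. Put
\[
 \Psi_v=\E\,2^{F_v(W)},\qquad \Psi_{uv}=\E\,2^{F_{uv}(W)}.
\]
These numbers are finite and positive. We shall compare $\Psi_{uv}$ with
both $\Psi_u$ and $\Psi_v$. The next lemma is the only place
where~\eqref{eq:light-cycles} is used.

\begin{lemma}\label{lem:extend}
Let $uv\in A(D)$, and let $P$ be a path with root $u$ supported by a
word $W$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $v\notin V(P)$, then $F_{uv}(W)\ge\omega(P)$.
\item If $v\in V(P)$, then $W$ has an initial segment $Xv$ such that
$F_{uv}(X)\ge\omega(P)-1$.
\end{enumerate}
In particular, $F_{uv}(W)\ge F_u(W)-1$ for every word $W$.
\end{lemma}

\begin{proof}
Write $P=v_0\ldots v_\ell$, where $v_\ell=u$. If $v\notin V(P)$, then
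$v_0\ldots v_\ell v$ is a path of weight $\omega(P)+\omega(uv)$ supported
by $Wu$. This proves~(i).

Suppose that $v=v_j$. As $D$ has no loops, $j<\ell$. Since $W$ supports
$P$, it has an initial segment $Xv$ with $v_0\ldots v_{j-1}\preceq X$.
The subpath $v_j\ldots v_\ell$ and the arc $uv$ form a cycle $C$. The
path $Q=v_0\ldots v_j$ has root $v$ and is supported by $Xu$, so
\[
 F_{uv}(X)\ge\omega(Q)-\omega(uv)=\omega(P)-\omega(C)\ge\omega(P)-1.
\]
This proves~(ii). For the last assertion, take $P$ of weight $F_u(W)$ and
use the monotonicity of $F_{uv}$.
\end{proof}

\subsection{The arcs entering and leaving a vertex}

For each arc $uv$, put
\begin{equation}\label{eq:errors}
 \alpha(uv)=\log_2\frac{2^{\omega(uv)}\Psi_{uv}}{\Psi_v},\qquad
 \beta(uv)=\left(\log_2\frac{\Psi_u}{\Psi_{uv}}\right)_+.
\end{equation}

\begin{proposition}[Entering arcs]\label{prop:entering}
The function $\alpha$ is nonnegative, and every $v\in V$ satisfies
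\[
 \sum_{u\in N^-(v)}\alpha(uv)\le3.
\]
\end{proposition}

\begin{proof}
Fix $v$, put $g=2^{F_v}$, and define $a_u$ for $u\in V$ by
$\E g(Wu)=(1+a_u)\Psi_v$. Monotonicity gives $a_u\ge0$, and
Lemma~\ref{lem:append} gives $\sum_{u\in V}a_u\le2$. If $u\in N^-(v)$,
then $2^{\omega(uv)}\Psi_{uv}=\E g(Wu)$, so
\[
 0\le\alpha(uv)=\log_2(1+a_u)\le\frac{a_u}{\ln2}.
\]
The result follows because $2/\ln2<3$.
\end{proof}

For the leaving arcs we work with one weight level at a time. For an arc
$uv$ and $y\in\R$, define the \emph{loss} and the \emph{gain} at level
$y$ by
\[
 \begin{split}
 \lambda_{uv}(y)&=\mu\{W:F_u(W)\ge y>F_{uv}(W)\},\\
 \gamma_{uv}(y)&=\mu\{W:F_{uv}(W)\ge y>F_u(W)\}.
 \end{split}
\]

\begin{lemma}\label{lem:level}
For every $u\in V$ and $y\in\R$,
\[
 \sum_{v\in N^+(u)}
 \left(\lambda_{uv}(y)-\frac12\gamma_{uv}(y-1)\right)_+
 \le\frac32\,\mu\{W:F_u(W)\ge y-1\}.
\]
\end{lemma}

\begin{proof}
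We apply Theorem~\ref{thm:relative} with $S=N^+(u)$ and the increasing
families
\[
 \cA=\{W:F_u(W)\ge y\},\quad
 \cB=\{W:F_u(W)\ge y-1\},\quad
 \cC_v=\{W:F_{uv}(W)\ge y-1\}.
\]
Here $\mu(\cC_v\setminus\cB)=\gamma_{uv}(y-1)$, so it is enough to show
that $\lambda_{uv}(y)\le\mu(\cL_v)$ for each $v\in S$.

Let $Z$ be a word with $F_u(Z)\ge y>F_{uv}(Z)$. Then $Z\in\cA$, and
$Z\in\cC_v$ by the last assertion of Lemma~\ref{lem:extend}. Write $Z=UW$
with $U\in\cC_v^\circ$. Suppose that $U(W-v)\in\cA$, and let $P$ be a
path with root $u$ and weight at least $y$ supported by $U(W-v)$. The
word $Z$ also supports $P$. Since $F_{uv}(Z)<y$,
Lemma~\ref{lem:extend}(i) shows that $v\in V(P)$. By
Lemma~\ref{lem:extend}(ii), the word $U(W-v)$ has an initial segment $Xv$
with $X\in\cC_v$. The letter $v$ does not occur in $W-v$, so $Xv$ is an
initial segment of $U$. Thus a proper initial segment of $U$ lies in
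$\cC_v$, contrary to $U\in\cC_v^\circ$. Hence $U(W-v)\notin\cA$, and
$Z\in\cL_v$.
\end{proof}

\begin{proposition}[Leaving arcs]\label{prop:leaving}
Every $u\in V$ satisfies
\[
 \sum_{v\in N^+(u)}\beta(uv)\le6.
\]
\end{proposition}

\begin{proof}
For real $a$ we have $2^a=\ln2\int_{-\infty}^a2^y\,dy$. Applying this to
$F_u(W)$ and $F_{uv}(W)$ and taking expectations, we obtain
\[
 \begin{split}
 \Psi_u-\Psi_{uv}
 &=\ln2\int_{\R}2^y\bigl(\lambda_{uv}(y)-\gamma_{uv}(y)\bigr)\,dy\\
 &=\ln2\int_{\R}2^y
 \left(\lambda_{uv}(y)-\frac12\gamma_{uv}(y-1)\right)dy.
 \end{split}
\]
In the second line we shifted the variable in the gain term; both
$\lambda_{uv}$ and $\gamma_{uv}$ are step functions of bounded support.
Lemma~\ref{lem:level} now gives
\begin{equation}\label{eq:total-loss}
 \begin{split}
 \sum_{v\in N^+(u)}(\Psi_u-\Psi_{uv})_+
 &\le\frac32\ln2\int_{\R}2^y\mu\{W:F_u(W)+1\ge y\}\,dy\\
 &=\frac32\,\E\,2^{F_u(W)+1}=3\Psi_u.
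 \end{split}
\end{equation}

Put $b_v=(1-\Psi_{uv}/\Psi_u)_+$, so that $\beta(uv)=-\log_2(1-b_v)$.
By~\eqref{eq:total-loss}, $\sum_{v\in N^+(u)}b_v\le3$. The last assertion
of Lemma~\ref{lem:extend} gives $\Psi_{uv}\ge\Psi_u/2$, so
$0\le b_v\le1/2$. The convex function $-\log_2(1-b)$ agrees with $2b$ at
$b=0$ and $b=1/2$, and hence is at most $2b$ between these points.
Therefore $\beta(uv)\le2b_v$, and the result follows.
\end{proof}

\subsection{The potential}

It is classical that a weighted digraph has no cycle of positive weight
if and only if some function $\Phi$ on its vertices satisfies
$\omega(uv)\le\Phi(v)-\Phi(u)$ for every arc;
see~\cite[Chapter~8]{Sch03}. The two propositions give an approximate
version for cycles of bounded weight.

\begin{theorem}\label{thm:potential}
Let $D$ be a digraph, and let $\omega:A(D)\to\R$ give every cycle weight
at most $1$. Then there are functions $\Phi:V\to\R$ and
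$\alpha,\beta:A(D)\to[0,\infty)$ such that
\[
 \omega(uv)\le\Phi(v)-\Phi(u)+\alpha(uv)+\beta(uv)
 \qquad\text{for every arc }uv,
\]
and, for every vertex $v$,
\[
 \sum_{u\in N^-(v)}\alpha(uv)\le3,\qquad
 \sum_{u\in N^+(v)}\beta(vu)\le6.
\]
\end{theorem}

\begin{proof}
Put $\Phi(v)=\log_2\Psi_v$, and define $\alpha$ and $\beta$
by~\eqref{eq:errors}. For every arc $uv$,
\[
 \omega(uv)=\alpha(uv)+\Phi(v)-\log_2\Psi_{uv}
 \le\alpha(uv)+\Phi(v)-\Phi(u)+\beta(uv).
\]
The other assertions are Propositions~\ref{prop:entering}
and~\ref{prop:leaving}.
\end{proof}

\section{Proof of the main theorem}\label{sec:main-proof}

\subsection{Decomposing a circulation}

A \emph{circulation} in a digraph $D$ is a function
$f:A(D)\to[0,\infty)$ whose sum over the arcs entering any vertex equals
its sum over the arcs leaving that vertex. Let $f^-(v)$ and $f^+(v)$ be
the largest values of $f$ on an arc entering $v$ and on an arc leaving
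$v$, respectively, with the value zero if there is no such arc.

\begin{theorem}\label{thm:circulation}
For every circulation $f$ in a digraph $D$, there are numbers $z_C\ge0$,
indexed by the cycles of $D$, such that $\sum_{C\ni e}z_C=f(e)$ for every
arc $e$ and
\[
 \sum_Cz_C\le\sum_{v\in V}\bigl(3f^-(v)+6f^+(v)\bigr).
\]
\end{theorem}

\begin{proof}
We may assume that $f$ is not identically zero. Consider the linear
program that minimises $\sum_Cz_C$ subject to $z_C\ge0$ and
$\sum_{C\ni e}z_C=f(e)$ for all arcs $e$. It is feasible: the support of
a nonzero circulation contains a cycle, and subtracting a suitable
multiple of that cycle leaves a circulation with smaller support. The
objective is bounded below by zero. By linear programming duality, the
minimum equals $\sum_ef(e)\omega(e)$ for some $\omega:A(D)\to\R$
satisfying~\eqref{eq:light-cycles}.

Apply Theorem~\ref{thm:potential} to this weighting. Since $f$ is a
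circulation,
\[
 \sum_{uv\in A(D)}f(uv)\bigl(\Phi(v)-\Phi(u)\bigr)=0.
\]
Consequently,
\[
 \begin{split}
 \sum_{uv\in A(D)}f(uv)\omega(uv)
 &\le\sum_{uv\in A(D)}\bigl(f^-(v)\alpha(uv)+f^+(u)\beta(uv)\bigr)\\
 &\le\sum_{v\in V}\bigl(3f^-(v)+6f^+(v)\bigr),
 \end{split}
\]
as required.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
As $D$ is Eulerian, the constant function $1$ is a circulation.
Theorem~\ref{thm:circulation} gives a fractional cycle decomposition
$(z_C)$ of size at most $9n$. Let $M$ be the largest weight of a cycle.
We have $\sum_Cz_C\,\omega(C)=\omega(D)>0$, so $M>0$ and
\[
 \omega(D)\le M\sum_Cz_C\le9nM.
\]
This is the weighted assertion. Giving every arc weight $1$ yields a
cycle of length at least $m/(9n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part~(i) is Theorem~\ref{thm:circulation} for the constant circulation
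$1$.

For~(ii), repeatedly delete the arcs of a longest cycle, stopping early
if no arc remains. The digraph stays Eulerian, and by
Theorem~\ref{thm:main} each step multiplies the number of arcs by at most
$1-1/(9n)$. After at most $\lceil9n\ln d\rceil$ steps, at most $n$ arcs
remain, and these decompose into at most $n/2$ cycles. Since $d\ge1$
forces $n\ge2$, the total number of cycles is at most
$9n\ln d+1+n/2\le9n\ln d+n$.

For~(iii), we may assume that $D$ has an arc. Let $C$ be a cycle of
length at least $d/9$. A connected Eulerian digraph is strongly
connected, since each arc lies on a cycle. From any given vertex, follow
a shortest path to $V(C)$ and then all but one of the arcs of $C$. The
result is a path of length at least $d/9-1$.
\end{proof}

\begin{remark}
Let $c(e)$ be the length of a longest cycle through the arc $e$ of an
Eulerian digraph. The weighting $\omega(e)=1/c(e)$ gives each cycle
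weight at most $1$, so Theorem~\ref{thm:main} implies
$\sum_e1/c(e)\le9n$. In particular, for every $k$, all but at most $9kn$
arcs lie on a cycle of length greater than $k$.
\end{remark}

\section{Concluding remarks}\label{sec:remarks}

We have not determined the best constant in Theorem~\ref{thm:main}.
Gluing complete digraphs of order $k$ at single vertices in a tree-like
way gives Eulerian digraphs with $k(n-1)$ arcs and no cycle longer than
$k$. The exact analogue of the Erd\H{o}s--Gallai theorem would say that
these examples are extremal, that is, that a cycle of length at least
$m/(n-1)$ always exists. Our argument does not give this.

Nor do we prove the integral form of the decomposition conjecture.
Corollary~\ref{cor:main}(i) shows that no weighting of the arcs can
certify that more than $9n$ cycles are needed. What remains is to round a
fractional decomposition with a smaller loss than the logarithmic factor
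in Corollary~\ref{cor:main}(ii).

The balance of degrees is used only to cancel the potential in
Section~\ref{sec:main-proof}, and Theorem~\ref{thm:relative} makes no
reference to arcs. The method may therefore apply to other structures
that are built by moving a root and lose a bounded amount when they meet
themselves.

\end{document}
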